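# Rigorous bounds on the specific heat of the $x-y$ model near the superfluid transition

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove power-law bounds on the energy density and the specific heat of the three-dimensional $x-y$ model in cubes $L\times L\times L$, in films $L\times L\times H$, and in the bulk. The following statements hold up to logarithmic factors. At every temperature, including the transition temperature $T_\lambda$, the energy density of a cube or a film differs from its bulk value by at most $L^{-1/2}$ or $H^{-1/2}$, and the specific heat of a cube is at most $L^2$. The bulk energy density is Hölder continuous in the temperature with exponent $1/4$. When $T_\lambda$ is approached from above the exponent improves to $1/2$, so that the specific heat exponent obeys $\alpha\le 1/2$. No scaling hypothesis is used.

## 1 Introduction

Finite-size scaling theory [1] describes how the singularities of a continuous phase transition are rounded in a sample of linear size $L$. For the energy density $E$ and the specific heat $c$ at the critical temperature it predicts

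$$E(T_\lambda,L)\simeq E_0+E_1L^{(\alpha-1)/\nu},\qquad c(T_\lambda,L)\simeq c_0+c_1L^{\alpha/\nu}.\tag{1}$$

With $t=T/T_\lambda-1$, the bulk energy should contain a singular term proportional to $|t|^{1-\alpha}$ above $T_\lambda$ and to $|t|^{1-\alpha'}$ below it, where $\alpha'=\alpha$ is expected.

The superfluid transition of $^4$He provides the most precise experimental test of these ideas [2]. Its universality class is represented by the $x-y$ model on the simple cubic lattice,

$$\mathcal H=-\sum_{\langle x,y\rangle}\vec s_x\cdot\vec s_y,\qquad \vec s_x=(\sigma_x,\pi_x)=(\cos\theta_x,\sin\theta_x).\tag{2}$$

Schultka and Manousakis [3] simulated this model in periodic cubes and films. They fitted their data to the forms (1) and obtained $\alpha/\nu=-0.026(8)$. Later simulations [4] and the conformal bootstrap [5] give $\nu\approx0.6717$ and $\alpha\approx-0.015$, and the specific heat of films has been computed accurately [6].

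Much less has been proved. The model orders at low temperature [7]. Its translation-invariant states are classified at all but countably many temperatures [8], a statement that gives no information at $T_\lambda$ and no rate of convergence. D'Alimonte and Lammers [9] showed that the free energy is analytic where correlations decay exponentially, and they list the continuity of the transition among the open problems. The closest earlier bound on the specific heat is Sokal's estimate by the bubble diagram [10, 11]. In three dimensions it gives $\alpha\le\gamma/2$, where $\gamma\ge1$ is the susceptibility exponent. We know of no published proof for the model (2) that $\alpha<1$, or that the finite-size correction to the energy at $T_\lambda$ decays as a power of $L$.

Here we establish such bounds. Fix a compact interval of positive temperatures with $T_\lambda$ in its interior. Throughout, $T$ lies in this interval, and $C$ and $a$ denote large and small positive constants that depend only on the interval. Put $D_L=L^{-1/2}(\ln L)^{3/2}$. We prove, for $L\ge3$ and $0<t\le1/2$,

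$$|E(T,L)-E(T,\infty)|\le C\,D_L,\tag{3}$$

$$c(T,L)\le C\,L^2(\ln L)^3,\tag{4}$$

$$0\le E((1+t)T,\infty)-E(T,\infty)\le C\,t^{1/4}\,(\ln t^{-1})^{3/2},\tag{5}$$

$$0\le E((1+t)T_\lambda,\infty)-E(T_\lambda,\infty)\le C\,t^{1/2}\,\ln t^{-1}.\tag{6}$$

For films, (3) holds with $L$ replaced by the thickness $H$. These inequalities are not sharp and do not refine the numerical values of the exponents. Their merit is that they hold for the lattice model itself, without assuming scaling or the order of the transition.

The mechanism is the following. Transverse correlations are sums over random walks, and each walk weakens the bonds that it touches. This weakening costs more in a state whose neighboring spins are better aligned. If two comparable states had noticeably different energies, long walks would therefore be strongly suppressed in the more ordered one. But these are the walks that carry its order.

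Section 2 defines the quantities and collects the properties of the random walks. Section 3 proves the basic comparison inequality and bounds the influence of the boundary. Section 4 treats the cube and the bulk limit, Section 5 treats films, and Section 6 is a summary.

## 2 Definition of the physical quantities and random-walk method

Set $k_B=1$ and $\beta=1/T$, and write $\varepsilon_b=\vec s_x\cdot\vec s_y$ for a bond $b=\{x,y\}$. On a lattice with $V$ sites, as in Ref. [3],

$$E=3-\frac1V\sum_b\langle\varepsilon_b\rangle,\qquad c=\frac{\partial E}{\partial T}=\frac{\beta^2}{V}\operatorname{Var}\Big(\sum_b\varepsilon_b\Big).\tag{7}$$

We also need the general weight $\exp(\sum_bJ_b\varepsilon_b+\sum_xh_x\sigma_x)$ with $J_b,h_x\ge0$. By Ginibre's inequality [12], $\langle\varepsilon_b\rangle$, $\langle\vec s_x\cdot\vec s_y\rangle$ and $m_x=\langle\sigma_x\rangle$ are nonnegative and nondecreasing in all the $J$'s and $h$'s.

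Let $|x|$ be the maximum norm and $\Lambda_R=\{x:|x|\le R\}$. The *free* box has $J=\beta$ and $h=0$. In the *wired* box the outside spins are frozen at $\theta=0$, so that $h_x$ equals $\beta$ times the number of outside neighbors of $x$.

Fix a lattice unit vector $\hat n$ and put $b(x)=\{x,x+\hat n\}$. Let $\varepsilon_R^{\rm f}$ and $\varepsilon_R^{\rm w}$ be the averages of $\varepsilon_{b(0)}$ in the free and the wired box $\Lambda_R$. Consider any system with coupling $\beta$ that contains $x+\Lambda_R$. Removing the remaining bonds, or applying an infinite field to the remaining sites, gives

$$\varepsilon_R^{\rm f}\le\langle\varepsilon_{b(x)}\rangle\le\varepsilon_R^{\rm w}.\tag{8}$$

In particular $\delta_R=\varepsilon^{\rm w}_R-\varepsilon^{\rm f}_R$ is nonnegative and nonincreasing. In growing wired boxes, $m_x$ decreases to the spontaneous magnetization $m(\beta)$. We define $1/T_\lambda=\beta_\lambda=\inf\{\beta:m(\beta)>0\}$, which is positive and finite [7].

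We use the random-walk representation of Brydges, Fröhlich and Spencer [13]. Given numbers $\tau_x\in[0,1/2]$, let $Z_\tau$ and $\langle\cdot\rangle_\tau$ refer to spins of length $r_x=(1-2\tau_x)^{1/2}$, with the same uniform measure on the angles. This is an $x-y$ model with couplings $J_{xy}r_xr_y$ and fields $h_xr_x$. Put $Z_\tau=0$ if some $\tau_x>1/2$.

For a walk $\omega=(\omega_0,\dots,\omega_n)$ with $|\omega|=n$ steps and $n_x$ visits to $x$, define

$$d\mu_\omega(\tau)=\frac{Z_\tau}{Z}\prod_{k=1}^nJ_{\omega_{k-1}\omega_k}\prod_{x:\,n_x>0}\frac{\tau_x^{n_x-1}\,d\tau_x}{(n_x-1)!},\qquad z(\omega)=\int d\mu_\omega,\tag{9}$$

with $\tau_x=0$ at unvisited sites. Then, for polynomial $F$ and $i=1,2$,

$$\langle s_x^iF\rangle=\sum_y\sum_{\omega:x\to y}\int d\mu_\omega(\tau)\Big\langle\frac{\partial F}{\partial s^i_y}+\delta_{i1}h_yF\Big\rangle_\tau .\tag{10}$$

Indeed, the divergence theorem on the disc at $x$ yields the zero-step walk and a remainder containing $\sum_yJ_{xy}\langle s^i_yF\rangle_\tau$. Iterating gives (10), and the iteration may also be stopped at any step. The formula applies equally to spins that are already shortened, and the $\tau$'s of successive walks add.

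Ginibre's inequality gives $\langle\varepsilon_b\rangle_\tau\le\langle\varepsilon_b\rangle$ and $\langle\sigma_x\rangle_\tau\le m_x$. Differentiating $\ln(Z_\tau/Z)$, we find that

$$Z_\tau/Z\le1\ \text{ is nonincreasing in all the }J\text{'s and }h\text{'s}.\tag{11}$$

Two special cases of (10) are

$$g(x,y):=\langle\pi_x\pi_y\rangle=\sum_{\omega:x\to y}z(\omega),\qquad \langle\vec s_x\cdot\vec s_y\rangle\le2g(x,y)+m_xm_y .\tag{12}$$

At $h=0$ we have $\langle\vec s_x\cdot\vec s_y\rangle=2g(x,y)$. By (11), $g$ is nonincreasing in the fields. So is every even moment $\langle\pi_{x_1}\cdots\pi_{x_{2k}}\rangle$, because repeated use of (10) writes it as a positive combination of ratios $Z_\tau/Z$ with coefficients independent of $h$.

The next two lemmas are variants of standard estimates [7, 11, 13, 14]. We prove them in the form needed here.

**Lemma 1.** *For bonds $b=\{x,x'\}$ and $b'=\{y,y'\}$,*

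$$\operatorname{Cov}(\varepsilon_b,\varepsilon_{b'})\le g(x,y)+g(x,y')+g(x',y)+g(x',y').\tag{13}$$

*If $h=0$, then also*

$$\operatorname{Cov}(\varepsilon_b,\varepsilon_{b'})\le 2g(x,y)g(x',y')+2g(x,y')g(x',y).\tag{14}$$

*Proof.* In $\langle\varepsilon_b\varepsilon_{b'}\rangle$ expand $\vec s_x$ by (10). If its walk ends on the field, expand the remaining factor $\sigma_{x'}$ as well. There are three kinds of terms.

1. No derivative acts on $\varepsilon_{b'}$. These are the terms of the expansion of $\langle\varepsilon_b\rangle$, each multiplied by some $\langle\varepsilon_{b'}\rangle_\tau\le\langle\varepsilon_{b'}\rangle$. Their sum is at most $\langle\varepsilon_b\rangle\langle\varepsilon_{b'}\rangle$.
2. The walk from $x$ ends on $\vec s_y$ and leaves the factor $\langle\vec s_{x'}\cdot\vec s_{y'}\rangle_\tau$. This factor is at most $1$, and at most $2g(x',y')$ if $h=0$. The same holds with $y$ and $y'$ exchanged.
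3. The walk from $x$ ends on the field, and the walk from $x'$ ends on $\sigma_y$ or $\sigma_{y'}$. Bound the leftover spin by $1$ and sum first over the walk from $x$, which gives a factor $\langle\sigma_x\rangle_\tau\le1$. What remains is at most $g(x',y)+g(x',y')$. These terms are absent if $h=0$. ∎

Let $G_0(x)\le C/(1+|x|)$ be the Green function of the lattice Laplacian on $\mathbb Z^3$, and write $\pi(f)=\sum_xf_x\pi_x$.

**Lemma 2.** *In every wired box, for $f\ge0$ and real $\lambda$,*

$$\langle e^{\lambda\pi(f)}\rangle\le e^{\lambda^2(f,G_0f)/\beta},\tag{15}$$

$$g(x,y)\le C/(1+|x-y|).\tag{16}$$

*If $\beta\le\beta_\lambda$, then (16) also holds in every free box.*

*Proof.* Take an even torus with $V$ sites in a uniform field $h>0$. For $f_0$ of zero mean, Gaussian domination [7] states that

$$\langle e^{\pi(f_0)}\rangle\le\exp[(f_0,(-\Delta)^{-1}f_0)/2\beta].$$

For the constant mode, rotation invariance gives

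$$\langle e^{q\sum_x\pi_x}\rangle=Z(\sqrt{h^2+q^2})/Z(h)\le e^{Vq^2/2h},$$

which tends to $1$ if $q=O(1/V)$. The Schwarz inequality now gives (15) on the torus as $V\to\infty$. Raising the field to infinity outside a box lowers all even moments of $\pi(f)$, and the odd ones vanish. Letting $h\to0$ in the box proves (15).

In growing wired boxes, $g(x,y)$ increases to a limit $g_\infty(x-y)$. Applying (15) to the indicator function of $\Lambda_{2r}$ gives $\sum_{|x|\le r}g_\infty(x)\le Cr^2$.

To obtain a pointwise bound we use the reflection argument of Ref. [14]. Take a wired box that is symmetric about a coordinate or diagonal plane through lattice sites, and let $\bar x$ be the mirror image of $x$. On one side of the plane put $\theta_x=\phi_x+\chi_x$ and $\theta_{\bar x}=\phi_x-\chi_x$, with $\chi=0$ on the plane. The exponent of the Boltzmann weight is then a polynomial with nonnegative coefficients in the sines and cosines of the $\phi$'s and $\chi$'s. Every monomial in these has a nonnegative integral. Hence, for $x,y$ on the same side,

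$$g(x,y)-g(x,\bar y)=2\langle\cos\phi_x\sin\chi_x\cos\phi_y\sin\chi_y\rangle\ge0 .$$

Successive reflections give $g_\infty(y)\le g_\infty(x)$ whenever $\|x\|_1\le|y|-2$ and the coordinates of $x-y$ have an even sum. Averaging over these $x$ proves (16).

In a free box, (12) and Ginibre's inequality give $2g(x,y)\le2g_\infty(x-y)+m(\beta)^2$. This proves the last claim for $\beta<\beta_\lambda$. It extends to $\beta_\lambda$ by continuity in a finite box. ∎

## 3 Finite-size properties of the energy density

We compare two systems in the same box $\Lambda_M$. System 1 is free or wired and has coupling $\beta_1$. System 2 is free and has coupling $\beta_2\le\beta_1$. For a set $A$ of sites put

$$X_A=\sum_{x\in A}\varepsilon_{b(x)},\qquad \psi_A(u)=\ln\big\langle e^{-u(X_A-\langle X_A\rangle_1)}\big\rangle_1 .$$

All our results rest on the following inequality for individual walks.

**Proposition 3.** *Let $S$ be a set of sites visited by $\omega$. Assume that for every $x\in S$ the bond $b(x)$ lies in $\Lambda_M$ and*

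$$\langle\varepsilon_{b(x)}\rangle_1-\langle\varepsilon_{b(x)}\rangle_2\ge\Delta\ge0 .$$

*Let $0<\kappa\le e^{-6\beta_1}/8$, and assume $\psi_A(\beta_1\kappa)\le\Psi$ for all $A\subset S$. Then*

$$z_1(\omega)\le2\,(\beta_1/\beta_2)^{|\omega|}\,e^{\Psi-\beta_1\kappa\Delta|S|/2}\,z_2(\omega).\tag{17}$$

*Proof.* Multiply each coupling and each field by a factor in $[0,1]$, using the same factors in both systems. Then $\ln(Z_1/Z_2)$ is nondecreasing in each factor. For a bond, the derivative is $\beta_1\langle\varepsilon_b\rangle_1-\beta_2\langle\varepsilon_b\rangle_2$, evaluated in the modified systems, and this is nonnegative by Ginibre's inequality. For a field, only system 1 contributes.

Given $\tau$, let $A=\{x\in S:\tau_x\ge\kappa\}$. The factors produced by $\tau$ are at most $1-\kappa$ on the bonds $b(x)$ with $x\in A$, and at most $1$ elsewhere. Raising them to these values gives

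$$\frac{Z_{1,\tau}/Z_1}{Z_{2,\tau}/Z_2}\le\frac{\langle e^{-\beta_1\kappa X_A}\rangle_1}{\langle e^{-\beta_2\kappa X_A}\rangle_2}\le e^{\Psi-\beta_1\kappa\Delta|A|}.\tag{18}$$

In the last step we used Jensen's inequality in the denominator and $\langle X_A\rangle_2\ge0$.

It remains to show that $A$ is usually large. As a single $\tau_x$ runs through $[0,1/2]$, the quantity $\ln Z_{1,\tau}$ changes by at most $6\beta_1$. Under the probability measure $\mu_{1,\omega}/z_1(\omega)$, the event $\tau_x<\kappa$ therefore has probability at most $e^{6\beta_1}(2\kappa)^{n_x}\le1/4$ for each $x\in S$. By Markov's inequality, $|A|\ge|S|/2$ with probability at least $1/2$. Integrating (18) over this event gives (17). ∎

To use (17) we must bound $\psi_A$. The weakened bonds destroy reflection positivity, so the infrared bound does not apply to the modified system. We transfer it to that system through the relative entropy.

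**Lemma 4.** *Let system 1 be wired and $2\le R\le M$. Let $A$ contain at most one site of each shell $|x|=k$ with $0\le k<R$, and no other site. Then $\psi_A(u)\le3$ for $0\le u\le a(R\ln R)^{-1/2}$.*

*Proof.* Let $f_y$ be the number of bonds $b(x)$, $x\in A$, that contain $y$. Then

$$(f,G_0f)/\beta_1\le C\sum_{k,l<R}(1+|k-l|)^{-1}\le v:=CR\ln R .$$

Integrating (15) over a Gaussian $\lambda$ gives $\langle e^{\pi(f)^2/8v}\rangle_1\le\sqrt2$.

Let $\langle\cdot\rangle_{(u)}$ denote system 1 with the couplings of these bonds lowered by $u\le\beta_1$. Its relative entropy with respect to system 1 is $K=u\psi_A'-\psi_A$. We apply (13) and then the entropy inequality $\langle Y\rangle_{(u)}\le K+\ln\langle e^Y\rangle_1$:

$$\psi_A''(u)=\operatorname{Var}_{(u)}X_A\le\langle\pi(f)^2\rangle_{(u)}\le8v(K+1).$$

Since $K'=u\psi_A''$ and $K(0)=0$, it follows that $K+1\le e^{4vu^2}$. For $4vu^2\le1$ we thus have $\psi_A''\le24v$. With $\psi_A(0)=\psi_A'(0)=0$ this gives $\psi_A\le3$. ∎

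Let $W_R$ be the set of walks from the origin that end at their first visit to the shell $|x|=R$. Each of them visits every smaller shell, and we choose one visited site per shell to form $S$.

Suppose that system 1 is wired, and that the bond averages of the two systems differ by at least $\Delta$ on all $b(x)$ with $|x|<R$. Then (17), with $\kappa=a(R\ln R)^{-1/2}$, gives

$$z_1(\omega)\le C\,(\beta_1/\beta_2)^{|\omega|}\,e^{-a\Delta\sqrt{R/\ln R}}\,z_2(\omega),\qquad\omega\in W_R .\tag{19}$$

Moreover, since $g\le1$,

$$\sum_{\omega\in W_R}z_2(\omega)\le\sum_{|y|=R}g_2(0,y)\le CR^2 .\tag{20}$$

The same walks carry the magnetization. For $M\ge R$, stopping the expansion (10) of $\langle\sigma_0\rangle$ at the shell gives

$$m_0=\sum_{\omega\in W_R}\int d\mu_\omega(\tau)\,B_y(\tau),\qquad B_y(\tau)=h_y+\beta\sum_{y'\sim y}\langle\sigma_{y'}\rangle_\tau\le6\beta .\tag{21}$$

Here $y$ is the endpoint of $\omega$, and $y'$ runs over its neighbors in the box.

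**Theorem 1.** *For $R\ge2$, $\ \delta_R\le CD_R$.*

*Proof.* Take $M=R$ and $\beta_1=\beta_2=\beta$, with system 1 wired. For $|x|<R$ we have $\Lambda_R\subset x+\Lambda_{2R}$. By monotonicity in the volume, (19) therefore holds with $\Delta=\delta_{2R}$.

Next, (12) and $g_1\le g_2$ give $\varepsilon_R^{\rm w}\le2g_2(0,\hat n)+m_0=\varepsilon_R^{\rm f}+m_0$. Combining this with (19)–(21), we obtain

$$\delta_{2R}\le\delta_R\le m_0\le CR^2\exp\big(-a\,\delta_{2R}\sqrt{R/\ln R}\big).$$

So either $\delta_{2R}\le1/R$, or $a\,\delta_{2R}\sqrt{R/\ln R}\le\ln(CR^3)$. In both cases $\delta_{2R}\le CD_R$. The claim follows because $\delta_R$ is monotone. ∎

In particular $\varepsilon_R^{\rm f}$ and $\varepsilon_R^{\rm w}$ have a common limit $\varepsilon(\beta)$, and $E(T,\infty)=3-3\varepsilon(\beta)$.

## 4 The cubic geometry

In a periodic cube, (8) applies to every bond with $R=\lfloor L/2\rfloor-1$. Theorem 1 therefore gives the bound (3) on the energy density. Before turning to the specific heat of the cube, we determine how fast the bulk energy can vary with the temperature.

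**Theorem 2.** *Inequality (5) holds.*

*Proof.* Put $\beta_1=1/T$, $\beta_2=\beta_1/(1+t)$, $\Delta=\varepsilon(\beta_1)-\varepsilon(\beta_2)\ge0$ and $R=\lceil t^{-1/2}\rceil$. We must show that $\Delta\le CD_R$.

First let $\beta_1\le\beta_\lambda$. By (14) and (16),

$$\partial_\beta\varepsilon_R^{\rm f}\le C\sum_{|x|\le R}(1+|x|)^{-2}\le CR\qquad(\beta_2\le\beta\le\beta_1).$$

Hence $\Delta\le\delta_R+CtR\le CD_R$.

Now let $\beta_1>\beta_\lambda$, so that $m=m(\beta_1)>0$. Let system 1 be wired. Choose $M>R$ so large that $m\le m_x\le2m$ on $\Lambda_{R+1}$. Then $B_y\le12\beta_1m$ for all $y\in\Lambda_R$.

We show that most of the sum (21) comes from walks of length $O(R^2)$. The length $|\omega|$ is the number of ways of marking a time before the last one. If the walk is at $y$ at the marked time, the sum over its continuations is again $B_y(\tau)$. Thus, by (16),

$$\sum_{\omega\in W_R}|\omega|\int d\mu_{1,\omega}\,B\le12\beta_1m\sum_{|y|<R}g_1(0,y)\le C_1mR^2 .$$

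Walks with $|\omega|>2C_1R^2$ therefore contribute at most $m/2$ to $m_0\ge m$. The factor $m$ cancels, and we obtain

$$\sum_{\omega\in W_R,\ |\omega|\le2C_1R^2}z_1(\omega)\ge\frac1{24\beta_1}.\tag{22}$$

For these walks $(\beta_1/\beta_2)^{|\omega|}\le e^{2C_1tR^2}\le C$. The bond averages are at least $\varepsilon(\beta_1)$ in system 1 and at most $\varepsilon(\beta_2)$ in system 2, so (19) applies. Together with (20) and (22) it gives $1\le CR^2e^{-a\Delta\sqrt{R/\ln R}}$, that is, $\Delta\le CD_R$. ∎

Above $T_\lambda$ the stronger estimate (14) is available. It allows us to use all the sites of a walk instead of one site per shell.

**Theorem 3.** *Inequality (6) holds.*

*Proof.* We may assume that $t$ is small. Let both systems be free, with $\beta_1=\beta_\lambda$ and $\beta_2=\beta_\lambda/(1+t)$. Put $R=\lceil t^{-2}\rceil$ and $2\Delta=\varepsilon(\beta_1)-\varepsilon(\beta_2)$, and assume $\Delta>0$. Choose $M>R$ so large that the bond averages differ by at least $\Delta$ throughout $\Lambda_R$.

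*Step 1: the walks have large total weight.* By the argument of Simon and Lieb [15],

$$q:=6\beta_1\sum_{\omega\in W_R}z_1(\omega)\ge1 .\tag{23}$$

Otherwise, by continuity in the finite box, $q<1$ would also hold at some $\beta>\beta_\lambda$. By (11), the weights $z(\omega)$ in a large wired box are no larger than those in $\Lambda_M$. Then (21) gives $m_0\le q\max_{|y|\le R+1}m_y$. In the infinite-volume limit this reads $m(\beta)\le q\,m(\beta)$, so $m(\beta)=0$. This contradicts the definition of $\beta_\lambda$.

*Step 2: most walks visit many sites.* Let $\omega$ have $n$ steps and visit $N\le\rho(n+1)$ distinct sites. By (9), (11) and the multinomial theorem,

$$z_1(\omega)\le\beta_1^n\prod_x\frac1{n_x!}\le\beta_1^n\frac{N^{n+1}}{(n+1)!}\le\beta_1^n(3\rho)^{n+1}.$$

There are at most $6^n$ walks with $n$ steps, and $n\ge R$ in $W_R$. With $\rho=1/(36\beta_1)$, all such walks together have weight at most $C2^{-R}$.

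*Step 3: most walks are nowhere dense.* For $x\in\Lambda_R$ put

$$w(y)=(1+|y-x|)^{-2},\qquad U_x(\omega)=\sum_{k<|\omega|}w(\omega_k).$$

We bound an exponential moment of $U_x$ by Khas'minskii's method [16]. Expand $\prod_{k<|\omega|}(1+\lambda w(\omega_k))$ as a sum over sets of marked times, and cut the walk after each marked time. Sum over the pieces, starting with the last. Each piece gives a correlation $\langle\pi_y\pi_{y'}\rangle_\tau$, which at $h=0$ is at most $g_1(y,y')\le C/(1+|y-y'|)$. For $y\in\Lambda_R$ we have

$$\sum_{y'\in\Lambda_R}\frac{w(y')}{1+|y-y'|}\le C\ln R .$$

Hence, for $\lambda=a/\ln R$,

$$\sum_{\omega\in W_R}z_1(\omega)\,e^{\lambda U_x(\omega)/2}\le CR^2\sum_{j\ge0}(C\lambda\ln R)^j\le CR^2 .$$

Summing over $x$, we see that the walks with $\max_xU_x>C_2(\ln R)^2$ have total weight at most $1/R$, provided $C_2$ is large.

*Step 4: comparison.* Call $\omega\in W_R$ good if it is not excluded by Step 2 or Step 3. For small $t$, (23) shows that the good walks have total weight at least $1/(12\beta_1)$.

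For a good walk, let $S$ consist of all visited sites except the endpoint. Then $|S|\ge\rho|\omega|/2$. At $h=0$, lowering couplings lowers $g$. Thus (14), (16) and the bound on $U_x$ give, for $A\subset S$ and $0\le u\le\beta_1$,

$$\psi_A''(u)\le C\sum_{x,y\in S}(1+|x-y|)^{-2}\le C|S|(\ln R)^2 .$$

So we may take $\Psi=C\kappa^2|S|(\ln R)^2$ in (17). The choice $\kappa=a\Delta/(\ln R)^2$ gives

$$z_1(\omega)\le2\exp\Big[|\omega|\Big(t-\frac{a\Delta^2}{(\ln R)^2}\Big)\Big]z_2(\omega).$$

Suppose that $a\Delta^2/(\ln R)^2\ge2t$. Since $|\omega|\ge R$, (20) would then bound the weight of the good walks by $CR^2e^{-tR}$, which tends to zero with $t$. This is a contradiction. Therefore $\Delta\le C\,t^{1/2}\ln R$. ∎

We can now bound the specific heat of the cube.

**Theorem 4.** *Inequality (4) holds.*

*Proof.* We may assume that $L$ is large. Let $X=\sum_b\varepsilon_b$, $V=L^3$ and $u_0=1/(VD_L)\le L^{-5/2}$. For $|u|\le u_0$, (3) and (5) give

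$$|\langle X\rangle_{\beta+u}-\langle X\rangle_\beta|\le CV\big(D_L+L^{-5/8}(\ln L)^{3/2}\big)\le C/u_0 .$$

The difference on the left is the derivative with respect to $u$ of $\ln\langle e^{u(X-\langle X\rangle_\beta)}\rangle_\beta$. Integrating, we find $\langle\cosh u_0(X-\langle X\rangle_\beta)\rangle_\beta\le C$. Hence $\operatorname{Var}X\le C/u_0^2$, and (7) gives $c(T,L)\le CVD_L^2$. ∎

## 5 The film geometry

The bound (8) is local, so the same estimates apply to films. They also apply to free surfaces, which model the walls confining helium better than periodic boundary conditions do [3, 6].

**Theorem 5.** *Consider an $L\times L\times H$ lattice with $L\ge H\ge3$ and with periodic or free boundary conditions in each direction. Then, uniformly in $L$,*

$$|E(T,L,H)-E(T,\infty)|\le CD_H .\tag{24}$$

*Proof.* Let a bond be at distance $k$ from the nearest free surface, with $k=\infty$ if there is none. By (8), its average differs from $\varepsilon(\beta)$ by at most $\delta_R$, where $R=\min(k,\lfloor H/2\rfloor-1)$. Bonds with $R<2$ are bounded trivially. For each $k<H/2$, the fraction of bonds at distance $k$ is at most $C/H$. The bonds missing at the surfaces change $E$ by $O(1/H)$. By Theorem 1, the total error is at most

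$$CD_H+\frac CH\sum_{2\le k\le H}D_k\le CD_H .\qquad ∎$$

With (24) in place of (3), the proof of Theorem 4 also covers cubes with free surfaces.

For a film with $L\to\infty$ we do not obtain a useful bound on $c$ at a single temperature. We do control the quantity that a heat pulse measures, namely the mean $\bar c$ of the specific heat over an interval $[T,(1+t)T]$. Combining (24) with (5) gives, uniformly in $L$,

$$|\bar c_{\rm film}-\bar c_{\rm bulk}|\le CD_H/t,\tag{25}$$

$$\bar c_{\rm film}\le C\,t^{-3/4}(\ln t^{-1})^{3/2}\qquad\text{for } H^{-2}\le t\le1/2 .\tag{26}$$

Both estimates hold for every position of the interval, including one that contains the Kosterlitz–Thouless transition of the film.

## 6 Summary

We have proved that the energy density of the three-dimensional $x-y$ model approaches its bulk value at a power-law rate in cubes and in films, uniformly through the transition. We have also bounded the specific heat of cubes and the variation of the bulk energy with the temperature. If the asymptotic forms of Section 1 hold with nonzero amplitudes, their exponents must satisfy the following inequalities.

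| Exponent | Proved here | Numerical value [4, 5] |
|---|---|---|
| $\alpha$ (above $T_\lambda$) | $\le1/2$ | $-0.015$ |
| $\alpha'$ (below $T_\lambda$) | $\le3/4$ | $-0.015$ |
| $(1-\alpha)/\nu$ (energy of a cube) | $\ge1/2$ | $1.511$ |
| $\alpha/\nu$ (specific heat of a cube) | $\le2$ | $-0.022$ |

The first bound is the exponent of the Gaussian model in three dimensions. The other three are weaker than the Gaussian values, because they rely on the covariance bound (13) rather than (14). The inequality $\alpha<0$ indicated by Ref. [3] and by later work, and the existence of the finite-size scaling functions, remain unproved.
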